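\documentclass[10pt]{amsart}
\usepackage{tikz-cd}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{const}[thm]{Construction}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\logSH}{\mathrm{logSH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\SmlSm}{\mathrm{SmlSm}}
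\newcommand{\dSch}{\mathrm{dSch}}
\newcommand{\dAlg}{\mathrm{dAlg}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\sNis}{\mathrm{sNis}}
\newcommand{\divi}{\mathrm{div}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\dq}{/\!\!/}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Pro-cdh descent for logarithmic motivic spectra]{Pro-cdh descent and Weibel vanishing for logarithmic motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove pro-cdh descent and Weibel vanishing for every bounded below logarithmic motivic spectrum on finite dimensional noetherian schemes.
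This extends the theorems of Kerz, Strunk, and Tamme from K-theory to theories such as non-$\A^1$-invariant algebraic cobordism and stable cohomotopy.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{Par1,Par2}, Park used toric geometry to extend cohomology theories from schemes to log schemes, and he deduced that the K-theory of a singular base is representable in the logarithmic motivic homotopy category $\logSH$.
His method is now known to apply to every motivic spectrum: following Chen \cite{Chen}, Park \cite{Par3} identified $\logSH$ with the category $\MS$ of Annala, Hoyois, and Iwasa \cite{AI,AHI}.
Thus $\logSH$ contains many theories that detect singularities and nilpotent elements.
For K-theory, the basic tools for working with such schemes are pro-cdh descent and Weibel vanishing, both due to Kerz, Strunk, and Tamme \cite{KST}.
We show that these are general properties of motivic spectra:

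\begin{thm}\label{intro.1}
Let $X$ be a finite dimensional noetherian scheme, and let $E$ be a connective object of $\logSH(X)\simeq \MS(X)$, e.g., the sphere spectrum $\unit$ or the algebraic cobordism spectrum $\MGL$.
\begin{enumerate}
\item[\textup{(1)}] We have $E^{p,q}(X)=0$ whenever $p>q+\dim X$.
\item[\textup{(2)}] Let $Y\to X$ be a proper morphism that is an isomorphism outside a closed subscheme $Z$. Let $Z_n$ be the $n$th infinitesimal neighborhood of $Z$, and set $Y_n:=Y\times_X Z_n$. Then there is a long exact sequence of pro-abelian groups
\[
\cdots \to E^{p,q}(X)\to E^{p,q}(Y)\oplus \{E^{p,q}(Z_n)\}\to \{E^{p,q}(Y_n)\}\to E^{p+1,q}(X)\to \cdots.
\]
\end{enumerate}
\end{thm}

No prime is inverted, and resolution of singularities is not assumed.
We deduce (2) from a criterion that does not mention motivic spectra.
To state it and to explain the notation above, we need some definitions.
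Fix a finite dimensional noetherian scheme $S$.

\begin{df}\label{intro.2}
Let $\dSch/S$ be the $\infty$-category of noetherian derived $S$-schemes whose classical truncation is of finite type over $S$.
For $E\in \MS(S)$ and a derived $S$-scheme $X$, let $E_X\in \MS(X)$ be the pullback.
With $\bG:=\Sigma^{-1}(\P^1/1)$, we set
\[
E(X):=\hom_{\MS(X)}(\unit,E_X),
\quad
E^{p,q}(X):=\pi_{q-p}\big((\bG^{\otimes q}\otimes E)(X)\big).
\]
We say that $E$ is \emph{connective} if it lies in the subcategory generated under colimits and extensions by $\bG^{\otimes q}\otimes Y_+$ for $Y\in \Sm/S$ and $q\in \Z$.
We say that $E$ is \emph{bounded below} if some suspension of $E$ is connective.
\end{df}

Connective objects are stable under pullback and under $\bG^{\otimes q}\otimes -$.
The spectrum $\MGL$ is connective because it is a colimit of Thom spectra of rank $0$ virtual bundles on smooth schemes \cite{AHI}, and these bundles are Zariski locally trivial.

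\begin{df}\label{intro.3}
A \emph{bar triple} $(A,B,C)$ consists of maps of derived rings $A\to B\to C$ that are finite on $\pi_0$, together with an $A$-algebra map $B\to A$ whose kernel on $\pi_0$ is nilpotent.
Its \emph{bar construction} is the simplicial $C$-algebra $C\otimes_A B^{\otimes_A \bullet}$, whose colimit is $C\otimes_B A$.

For functions $g=(g_1,\ldots,g_r)$ on a derived scheme $X$, let $V(g)$ and $\Bl_g X$ be the derived pullbacks of the origin and of its blow-up along $g\colon X\to \A^r$.
\end{df}

\begin{df}\label{intro.4}
A \emph{geometric theory} is a functor $F\colon (\dSch/S)^\op\to \Sp$ satisfying the following conditions, where we write $F(A):=F(\Spec A)$.
\begin{enumerate}
\item[(i)] $F$ is a Zariski sheaf.
\item[(ii)] For all $X$ and $g$, we have $F(X)\simeq F(\Bl_g X)\times_{F(\P^{r-1}_{V(g)})}F(V(g))$.
\item[(iii)] For every bar triple, we have $\lvert F(C\otimes_A B^{\otimes_A \bullet})\rvert \simeq F(C\otimes_B A)$.
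\item[(iv)] If $A=\colim_{k\geq 0} A_k$ and $\pi_0A_k\cong \pi_0A$ for $k\gg 0$, then $\colim_k F(A_k)\simeq F(A)$.
\end{enumerate}
We say that $F$ is \emph{nil-bounded} if for every $d$, there exists $c$ such that the fiber of $F(T)\to F(T_\red)$ is $(-c)$-connective for every classical affine $T\in \dSch/S$ with $\dim T\leq d$.
\end{df}

For a closed subset $Z$ of $X$, evaluating $F$ on the formal completion $\wh{X}_Z$ gives a pro-spectrum $F(\wh{X}_Z)$, see Construction \ref{formal.2}.
A pro-spectrum is \emph{weakly zero} if all its homotopy pro-groups vanish.
A map is a \emph{weak isomorphism} if its cofiber is weakly zero, and a square is \emph{weakly cartesian} if its total fiber is weakly zero.
With this terminology, our results take the following form.

\begin{thm}\label{intro.5}
Let $F$ be a nil-bounded geometric theory.
Let $f\colon Y\to X$ be a proper morphism in $\dSch/S$ that is an isomorphism outside a closed subset $Z$ of $X$.
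Then the square
\[
\begin{tikzcd}
F(X)\ar[d]\ar[r]& F(\wh{X}_Z)\ar[d]\\
F(Y)\ar[r]& F(\wh{Y}_{f^{-1}(Z)})
\end{tikzcd}
\]
is weakly cartesian.
\end{thm}

\begin{thm}\label{intro.6}
For every $E\in \MS(S)$, the functor $X\mapsto E(X)$ is a geometric theory.
If $E$ is connective, then $E(X)$ is $(-\dim X)$-connective for every $X\in \dSch/S$.
In particular, Theorem \textup{\ref{intro.5}} applies to every bounded below $E$.
\end{thm}

Theorem \ref{intro.1} is the case $S=X$.
The boundedness hypothesis cannot be dropped, see Remark \ref{proof.2}.
As a consequence, cohomology with compact support is independent of the compactification, see Corollary \ref{proof.1}.

Let us compare with earlier work.
In the $\A^1$-invariant setting, Cisinski \cite{Cis} proved cdh descent for all motivic spectra.
His proof rests on the localization theorem, which fails in $\MS$.
Without $\A^1$-invariance, pro-cdh descent is known for K-theory and related localizing invariants \cite{KST,KeST}, for the cotangent complex \cite{KeST}, and for motivic cohomology \cite{EM,Bou}.
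Kelly and Saito \cite{KS} built a topology from this property.
Those proofs use perfect complexes or the cotangent complex, in particular to handle finite morphisms by pro-excision (see also \cite{Mor}).
No such description is available for a general motivic spectrum, and to our knowledge Theorem \ref{intro.1} is new for $\unit$ and $\MGL$.
The results of \cite{KST,KeST} are more general in another direction, since their descent theorems do not need finite dimension.
K-theory is represented by a motivic spectrum \cite{AI} and is nil-bounded for elementary reasons, so the finite dimensional case of \cite[Theorem A]{KST} is also an instance of our theorems.

Theorem \ref{intro.6} uses two recent preprints, Park's comparison \cite{Par3} and Zhang's six-functor formalism \cite{Zha}.
The statements we need are Theorems \ref{log.2} and \ref{nil.1} below.
Theorem \ref{intro.5} uses neither.
The proof has three parts.

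Part I. \emph{Weibel vanishing for classical schemes.}
In \S \ref{log}, we work in $\logSH$.
Its advantage over $\MS$ is that dividing covers do not increase dimension, while the interval $\square$ has dimension $1$.
This lets us follow the localization step by step.
The method is Ayoub's \cite{Ayo}, which Binda and Merici \cite{BM} adapted to logarithmic motives over a field.

Part II. \emph{Nilpotent thickenings.}
In \S \ref{formal}, we recall formal completions and cell attachments.
In \S \ref{nil}, we verify condition (iii) for motivic spectra by the Barr--Beck theorem.
We then use (iii) to pass connectivity estimates from classical rings to derived rings.

Part III. \emph{Closed immersions.}
The main new argument is in \S \ref{closed}, and it replaces pro-excision.
Suppose that $Z$ is defined by one function $x$.
The derived blow-up of $(x^N,0,\ldots,0)$ has the chart
\[
\Spec A[y_1,\ldots,y_j]\dq (x^Ny_1,\ldots,x^Ny_j).
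\]
These charts are exactly the terms of the bar construction that kills an element annihilated by $x^N$.
Hence blow-up excision controls the effect of killing $x$-torsion, and this proves Theorem \ref{intro.5} for closed immersions.
In \S \ref{proof}, we reduce to that case by derived blow-ups and the Raynaud--Gruson theorem, following the strategy of \cite{KST,KeST}.

\subsection*{Notation and convention}

Derived rings are animated commutative rings, and their tensor products and symmetric powers are derived.
All schemes are quasi-compact and quasi-separated.
We use the Nisnevich version of $\MS$.

\medskip
\begin{tabular}{l|l}
$\hom$, $\uHom$ & mapping spectrum, internal Hom\\
$X^\cl$, $X_\red$ & classical truncation of $X$, reduction of $X^\cl$\\
$X_x^h$ & henselization of $X$ at $x$\\
$\dAlg$ & derived rings $A$ equipped with $\Spec A\in \dSch/S$\\
$A\dq (x_1,\ldots,x_r)$ & derived ring of functions on $V(x_1,\ldots,x_r)$\\
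$\lvert V(g)\rvert$ & underlying closed subset of $V(g)$\\
$\Lambda_k$ & $\Sym_\Z(\Z[k])$\\
$\square$ & the log scheme $(\P^1,\infty)$
\end{tabular}

\section{Connectivity in logarithmic motivic homotopy theory}\label{log}

The purpose of this section is to prove Theorem \ref{intro.1}(1).
Later sections use only Lemma \ref{log.1} and Proposition \ref{log.6}.

\subsection{Preconnective presheaves}

We begin with a standard local-to-global estimate, cf.\ \cite[\S 3]{CM}.

\begin{lem}\label{log.1}
Let $F$ be a Nisnevich sheaf of spectra on the \'etale schemes over a noetherian scheme $Y$.
Extend $F$ by colimits to cofiltered limits of \'etale $Y$-schemes with affine transition maps.
Assume that $F(V_v^h)$ is $(-\dim \cO_{V,v})$-connective for every \'etale $V\to Y$ and $v\in V$.
Then $F(W)$ is $(-\dim W)$-connective for every such limit $W$ that is noetherian and finite dimensional.
\end{lem}
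\begin{proof}
We use induction on $\dim W$.
By Nisnevich excision, the coniveau filtration of $F(W)$ is a finite filtration whose $j$th graded piece is the direct sum of
\[
\fib\big(F(W_w^h)\to F(W_w^h-\{w\})\big)
\]
over the points $w$ with $\dim \cO_{W,w}=j$.
The source is a filtered colimit of spectra $F(V_v^h)$ with $\dim \cO_{V,v}=j$, so it is $(-j)$-connective.
The target is $(1-j)$-connective by induction.
Hence the $j$th graded piece is $(-j)$-connective.
\end{proof}

\begin{thm}[{Park \cite[Theorem 1.1]{Par3}}]\label{log.2}
For every scheme $X$, there is a symmetric monoidal equivalence $\MS(X)\simeq \logSH(X)$ sending $Y_+$ to $Y_+$ for $Y\in \Sm/X$.
\end{thm}

Until Proposition \ref{log.6}, let $X$ be an affine finite dimensional noetherian scheme.
We recall the following from \cite{BPO,BPO2}, see also \cite[\S 2]{Par1}.
Let $\SmlSm/X$ be the category of log schemes given by a smooth $X$-scheme with a relative strict normal crossing divisor.
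Let $\cC$ be the $\infty$-category of strict Nisnevich sheaves of spectra on $\SmlSm/X$ that are $\square$-invariant and invariant under dividing covers.
It is closed under colimits of presheaves, and we write $L$ for the symmetric monoidal localization from presheaves to $\cC$.
Then $\logSH(X)$ is obtained from $\cC$ by inverting $\bG$.

Dividing covers are monomorphisms that are stable under pullback and can be refined by toric resolution.
Hence they admit a calculus of right fractions, and the localization of presheaves at them is
\[
L_\divi F(Y)=\colim_{Y'\to Y}F(Y'),
\]
a filtered colimit over the dividing covers in $\SmlSm/X$.
Also, the cyclic permutation of $(\P^1/1)^{\otimes 3}$ is homotopic to the identity in $\cC$, see \cite[Proposition 3.2.16]{BPO2}.
By \cite[Corollary 2.22]{Rob}, $\logSH(X)$ is therefore given by sequential $\bG$-spectra.
In particular, $\bG^{\otimes q}\otimes Y_+$ represents the presheaf
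\begin{equation}\label{log.2.1}
\colim_{n\gg 0}\uHom\big(\bG^{\otimes n},\bG^{\otimes (n+q)}\otimes L(Y_+)\big).
\end{equation}

\begin{df}\label{log.3}
A presheaf of spectra $F$ on $\SmlSm/X$ is \emph{preconnective} if its strict Nisnevich stalk $F(Y_y^h)$ is $(-\dim \cO_{Y,y})$-connective for all $Y\in \SmlSm/X$ and $y\in Y$.
\end{df}

Preconnective presheaves are closed under colimits, extensions, strict Nisnevich sheafification $L_\sNis$, and tensor products with presheaves of connective spectra.

\begin{lem}\label{log.4}
Let $F$ be a preconnective strict Nisnevich sheaf.
Then the presheaves $L_\divi F$, $\Sigma\uHom(\square/1,F)$, and $\Sigma \uHom(\P^1/1,F)$ are preconnective.
\end{lem}
\begin{proof}
Let $Y\in \SmlSm/X$, $y\in Y$, and $e:=\dim \cO_{Y,y}$.
The underlying schemes of $Y_y^h\times \square$ and $Y_y^h\times \P^1$ have dimension $e+1$.
By Lemma \ref{log.1}, the values of $F$ on them are $(-e-1)$-connective.
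This proves the last two claims.

Every homotopy class in $(L_\divi F)(Y_y^h)$ comes from $F(W)$ with $W:=V'\times_V Y_y^h$, where $V$ is a Nisnevich neighborhood of $y$ and $V'\to V$ is a dividing cover.
The morphism $W\to Y_y^h$ is proper, and it is an isomorphism on the complement of the boundary.
The boundary is an effective Cartier divisor on $W$, so its complement is dense.
The dimension inequality gives $\dim W\leq e$.
Hence $F(W)$ is $(-e)$-connective by Lemma \ref{log.1}.
\end{proof}

\subsection{Localization and stabilization}

\begin{lem}\label{log.5}
The functor $L$ preserves preconnective presheaves.
The endofunctors $\bG\otimes -$ and $\uHom(\bG,-)$ of $\cC$ preserve preconnective objects.
\end{lem}
\begin{proof}
Let $Q:=\square/1$, which is a presheaf of connective spectra.
For a presheaf $F$, set
\[
\Phi F:=\cofib\big(Q\otimes \uHom(Q,F)\to F\big).
\]
The map $F\to \Phi F$ is inverted by $L$.
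It becomes null after applying $\uHom(Q,-)$, since this functor turns the evaluation map into a split epimorphism.
Its cofiber is $Q\otimes \Sigma \uHom(Q,F)$.
Hence by Lemma \ref{log.4}, $\Phi F$ is preconnective if $F$ is a preconnective strict Nisnevich sheaf.

It follows that $\Psi:=\Phi L_\sNis L_\divi L_\sNis$ preserves preconnective presheaves.
Each of the three conditions defining $\cC$ is stable under filtered colimits, and $\uHom(Q,-)$ commutes with colimits.
Hence $\colim_n\Psi^nF$ lies in $\cC$, so it is $LF$.
This proves the first claim.

Consider the square
\[
\begin{tikzcd}
(\P^1,0+\infty)\ar[r]\ar[d]& (\P^1,0)\ar[d]\\
(\P^1,\infty)\ar[r]& \P^1.
\end{tikzcd}
\]
Over each standard chart of $\P^1$, two parallel arrows are isomorphisms, so the square becomes cocartesian in $\cC$.
The two middle terms are isomorphic to $\square$.
Hence $\bG\simeq L((\P^1,0+\infty)/1)$, and the claim for $\bG\otimes -$ follows from the first claim.
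Finally, $\uHom(\bG,-)\simeq \Sigma\uHom(\P^1/1,-)$, to which Lemma \ref{log.4} applies.
\end{proof}

\begin{prop}\label{log.6}
Let $X$ be a finite dimensional noetherian scheme, and let $E\in \MS(X)$ be connective.
Then $E(X)$ is $(-\dim X)$-connective.
\end{prop}
\begin{proof}
By Lemma \ref{log.1}, it suffices to show that the stalk $E(X_x^h)$ is $(-\dim \cO_{X,x})$-connective for all affine $X$ and all $x\in X$.
This condition is stable under colimits and extensions in $E$, so we may assume $E=\bG^{\otimes q}\otimes Y_+$.
The presheaf \eqref{log.2.1} is preconnective by Lemma \ref{log.5}.
We conclude by Theorem \ref{log.2}.
\end{proof}

\section{Formal completions and cells}\label{formal}

This section collects standard facts on derived rings in the form that we need.

\subsection{Formal completions}

For a closed subset $Z$ of a derived scheme $X$, let $\wh{X}_Z$ be the subfunctor of $X$ consisting of the points that land set-theoretically in $Z$.

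\begin{lem}\label{formal.1}
Let $X=\Spec A$, and let $Z=\lvert V(x_1,\ldots,x_r)\rvert$.
\begin{enumerate}
\item[\textup{(1)}] We have $\wh{X}_Z\simeq \colim_n V(x_1^n,\ldots,x_r^n)$ as functors on derived rings.
\item[\textup{(2)}] If $A$ is classical and noetherian, then $\wh{X}_Z\simeq \colim_n \Spec A/I^n$, where $I:=(x_1,\ldots,x_r)$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\wh{X}_{Z\cap Z'}=\wh{X}_Z\times_X\wh{X}_{Z'}$, we reduce by induction to $r=1$.
Write $x:=x_1$.

(1) The fiber of the colimit over a point $A\to R$ is the colimit of the spaces of paths from $x^n$ to $0$ in $R$, along multiplication by $x$.
It is empty unless $x$ is nilpotent in $\pi_0R$.
In that case, it is nonempty with homotopy groups $(\pi_{i+1}R)[1/x]=0$ for $i\geq 0$.

(2) Choose $e$ such that $x^e$ kills the $x$-power torsion of $A$.
The transition map $A\dq x^{n+e}\to A\dq x^n$ is zero on $\pi_1$, and its target is $1$-truncated.
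It therefore extends over the $2$-cells that kill $\pi_1$ of the source, so it factors through $A/x^{n+e}$.
The composite $A/x^{n+e}\to A\dq x^n\to A/x^n$ is the projection, since it is an $A$-algebra map.
Hence the two towers are pro-isomorphic.
\end{proof}

\begin{const}\label{formal.2}
Let $F$ be a Zariski sheaf of spectra on $\dSch/S$.
In the situation of Lemma \ref{formal.1}, define the pro-spectrum
\[
F(\wh{X}_Z):=\{F(V(x_1^n,\ldots,x_r^n))\}_n.
\]
Ind-affine schemes embed fully faithfully into functors, so this is independent of choices and functorial in $(X,Z)$.
It satisfies Zariski descent in $X$ because finite limits of pro-spectra are computed levelwise.
We extend it by descent to all $X\in \dSch/S$.
The displayed formula remains valid whenever $Z$ is defined by global functions.
If $X$ is classical, then Lemma \ref{formal.1}(2) gives $F(\wh{X}_Z)\simeq \{F(Z_n)\}_n$.

For $Y\to X$, we denote the preimage of $Z$ also by $Z$, and we set
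\[
F(Y;Z):=\fib\big(F(Y)\to F(\wh{Y}_Z)\big).
\]
This vanishes if $Y$ lies set-theoretically over $Z$.
We write $F(A;x)$ when $Y=\Spec A$ and $Z=\lvert V(x)\rvert$.
Theorem \ref{intro.5} says that $F(X;Z)\to F(Y;Z)$ is a weak isomorphism.
Weakly zero pro-spectra are closed under finite limits, so this assertion is Zariski local on $X$.
\end{const}

\subsection{Attaching cells}

\begin{const}\label{formal.3}
Let $M$ be a connective $A$-module, and let $\alpha\colon M\to A$ be an $A$-linear map.
We set
\[
A_\alpha:=A\otimes_{\Sym_A(M)}A,
\]
where $\Sym_A(M)$ maps to the left factor by $\alpha$ and to the right factor by $0$.
Then $\pi_0A_\alpha=\pi_0A/\alpha(\pi_0M)$, and $A_0\simeq \Sym_A(M[1])$ for the zero map.
If $\alpha\colon A\to A$ is multiplication by $a$, then $A_\alpha=A\dq a$.

The $A$-module $A_\alpha$ has an exhaustive filtration with graded pieces
\[
\Sym^j_A(M[1])\simeq (\textstyle\bigwedge^j_AM)[j],\quad j\geq 0,
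\]
in which the pieces with $j\leq 1$ form $\cofib(\alpha)$, see \cite[\S 25.2]{Lur}.
In particular, if $A\in \dAlg$ and every $\pi_iM$ is finitely generated, then $A_\alpha\in \dAlg$.
\end{const}

\begin{lem}\label{formal.4}
Let $A\to A'$ be a map in $\dAlg$ that is surjective on $\pi_0$.
Then there is a factorization
\[
A=A^{(0)}\to A^{(1)}\to \cdots \to A'
\]
such that $A^{(k)}\to A'$ has $k$-connective fiber and $A^{(k+1)}$ is obtained from $A^{(k)}$ by finitely many steps $C\mapsto C_\alpha$ with $\alpha\colon C[k]\to C$.
If $A\to A'$ has $k$-connective fiber, then we can take $A^{(k)}=A$.

If $A[1/x]\simeq A'[1/x]$ for some $x\in \pi_0A$, then we can instead use maps of the form $\alpha\colon (C\dq x^N)[k]\to C$.
\end{lem}
\begin{proof}
Assume that the fiber $K$ of $A\to A'$ is $k$-connective.
Then $\pi_kK$ is finitely generated.
Choose a finite sum $M$ of copies of $A[k]$ with a map $M\to K$ that is surjective on $\pi_k$.
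In the last case, $\pi_kK$ is killed by some $x^N$, so we can instead take copies of $(A\dq x^N)[k]$.

Let $\alpha\colon M\to A$ be the composite.
We obtain maps $\cofib(\alpha)\to A_\alpha\to A'$.
The fiber of the composite is $\cofib(M\to K)$, which is $(k+1)$-connective.
The fiber of the first map is $(k+1)$-connective by the filtration in Construction \ref{formal.3}.
Hence so is the fiber of $A_\alpha\to A'$.
We can attach the summands of $M$ one at a time, and in the last case we have $A_\alpha[1/x]\simeq A[1/x]$.
Now iterate.
\end{proof}

\section{Nilpotent thickenings}\label{nil}

We first show that motivic spectra give geometric theories.
We then derive two connectivity estimates from conditions (iii) and (iv) in Definition \ref{intro.4}.

\subsection{Motivic spectra are geometric theories}

Recall from \cite{AHI} that $\MS(X)$ is compactly generated by $\bG^{\otimes q}\otimes T_+$ for $q\in \Z$ and affine $T$ smooth over $X$.
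Its objects satisfy Nisnevich descent and excision for blow-ups of smooth $X$-schemes along smooth centers.
Also, $A\mapsto E(A)$ preserves filtered colimits.

We call a morphism of derived schemes \emph{projective} if it is a closed immersion followed by a projection $\P^n_X\to X$.
We use the following part of the six-functor formalism.

\begin{thm}[{Zhang \cite[Theorem 1.1 and \S 4]{Zha}}]\label{nil.1}
Let $f\colon Y\to X$ be a projective morphism of derived schemes.
Then $f_*\colon \MS(Y)\to \MS(X)$ commutes with every base change $X'\to X$ and satisfies the projection formula.
\end{thm}

For such $f$, consider the commutative algebra $h_X(Y):=f_*\unit$.
Theorem \ref{nil.1} gives
\begin{equation}\label{nil.1.1}
E(Y)\simeq \hom(\unit,h_X(Y)\otimes E_X),
\quad
h_X(Y)\otimes h_X(Y')\simeq h_X(Y\times_XY').
\end{equation}
A map of derived rings that is finite on $\pi_0$ is projective: a choice of generators gives a closed immersion into $\A^n$ whose image is also closed in $\P^n$.

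\begin{prop}\label{nil.2}
For every $E\in \MS(S)$, the functor $X\mapsto E(X)$ is a geometric theory.
\end{prop}
\begin{proof}
Conditions (i) and (iv) were recalled above.

For (ii), let $P:=\A^r_S$.
Apply $h_P$ to the blow-up square of the origin of $P$.
The resulting square in $\MS(P)$ is cartesian.
Indeed, $\hom(\bG^{\otimes q}\otimes T_+,-)$ with $T\in \Sm/P$ takes it to the value of $\bG^{\otimes -q}$ on the blow-up square of the smooth $S$-scheme $T$ along the smooth center $T\times_PS$.
Now pull back along $g\colon X\to P$ using Theorem \ref{nil.1}, and apply \eqref{nil.1.1}.

For (iii), let $(A,B,C)$ be a bar triple, and consider the morphisms
\[
\Spec A\xrightarrow{u}\Spec B\xrightarrow{f}\Spec A.
\]
Let $T$ be a smooth affine $B$-scheme, and set $T':=f^*u^*T$.
Since $fu$ is the identity, we have $u^*T\simeq u^*T'$.
Since $T'$ is smooth and $u$ is defined by a nilpotent ideal on $\pi_0$, this isomorphism lifts to a map $T\to T'$.
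The lift is an isomorphism by flatness.
Hence the image of $f^*\colon \MS(A)\to \MS(B)$ generates, so $f_*$ is conservative.
Also, $f_*$ preserves colimits since $f^*$ preserves compact objects.
By the projection formula and \cite[Proposition 5.29]{MNN}, $f_*$ induces a symmetric monoidal equivalence
\[
\MS(B)\simeq \mathrm{Mod}_{h_A(B)}(\MS(A)).
\]
Under this equivalence, the second formula in \eqref{nil.1.1} over $B$ becomes
\[
h_A(C)\otimes_{h_A(B)}\unit \simeq h_A(C\otimes_BA).
\]
By the same formula over $A$, the functor $h_A$ preserves finite coproducts of algebras.
It therefore takes $C\otimes_AB^{\otimes_A\bullet}$ to the bar construction that computes the left-hand side.
We obtain $\lvert h_A(C\otimes_AB^{\otimes_A\bullet})\rvert\simeq h_A(C\otimes_BA)$.
To conclude, apply the colimit preserving functor $\hom(\unit,-\otimes E_A)$.
\end{proof}

\subsection{Connectivity estimates}

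In the rest of this section and in \S \ref{closed}, we assume that $S=\Spec R$ is affine.
We write $\dim A:=\dim \pi_0A$.

\begin{prop}\label{nil.3}
Let $H\colon \dAlg\to \Sp$ be a functor satisfying conditions \textup{(iii)} and \textup{(iv)} in Definition \textup{\ref{intro.4}}.
If $H(A)$ is $(-c)$-connective for all classical $A$ with $\dim A\leq d$, then the same holds for all $A\in \dAlg$ with $\dim A\leq d$.
\end{prop}
\begin{proof}
Let $\cQ$ be the class of classical rings that are finite free over $\Z$ and have reduction $\Z$.
It is closed under tensor products.
Call $A\in \dAlg$ \emph{good} if $\dim A\leq d$ and $H(A\otimes_\Z Q)$ is $(-c)$-connective for every $Q\in \cQ$.
Classical rings of dimension $\leq d$ are good.
If $A$ is good, then so are $A\otimes_\Z Q$ and every retract of $A$.
Bar triples are stable under base change, so (iii) shows that the colimit of a bar construction is good if all its terms are good.

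Step 1. \emph{If $A$ is good and $a\in \pi_0A$ is nilpotent, then $A\dq a$ is good.}
Set $B_m:=A\otimes_\Z\Z[y]/y^m$.
By Lemma \ref{formal.1}(1), the two maps $A[y]\to A$ given by $y\mapsto a$ and $y\mapsto 0$ factor compatibly through $B_m$ for $m\gg 0$.
This gives bar triples $(A,B_m,A)$ whose bar constructions have good terms.
Hence $A\otimes_{B_m}A$ is good.
Since $\colim_m\Spec B_m$ is a subfunctor of $\Spec A[y]$, we have
\[
\colim_m\Spec(A\otimes_{B_m}A)\simeq \Spec(A\otimes_{A[y]}A)=\Spec(A\dq a).
\]
The identity of the right-hand side factors through some stage.
Thus $A\dq a$ is a retract of a good ring.

Step 2. \emph{If $A$ is good, $k\geq 1$, and $\alpha\colon A[k]\to A$, then $A_\alpha$ is good.}
The ring $A\otimes_\Z\Lambda_k$ is obtained from the zero map $A[k-1]\to A$ by Construction \ref{formal.3}.
Hence $-\otimes_\Z\Lambda_k$ preserves good rings, by Step 1 if $k=1$ and by induction on $k$ otherwise.
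Now $A_\alpha$ is the colimit of the bar construction of a triple $(A,A\otimes_\Z\Lambda_k,A)$, whose terms $A\otimes_\Z\Lambda_k^{\otimes j}$ are good.

Step 3. \emph{The general case.}
Let $\dim A\leq d$.
Choose a map $P\to A$ from a finitely generated polynomial $R$-algebra that is surjective on $\pi_0$, with kernel $I$.
By Lemma \ref{formal.1}(2), it factors through some $P/I^m$, which is good.
Apply Lemma \ref{formal.4} to $P/I^m\to A$.
The kernel on $\pi_0$ is nilpotent, so every term of the factorization is good by Steps 1 and 2.
We conclude by (iv).
\end{proof}

\begin{prop}\label{nil.4}
Let $F$ be a nil-bounded geometric theory, and let $d\geq 0$.
Then there exists $c$ with the following property.
Let $A\to A'$ be a map in $\dAlg$ with $\dim A\leq d$.
\begin{enumerate}
\item[\textup{(1)}] If $A_\red\cong A'_\red$, then $\cofib(F(A)\to F(A'))$ is $(-c)$-connective.
\item[\textup{(2)}] If $A\to A'$ has $k$-connective fiber with $k\geq 1$, then $\cofib(F(A)\to F(A'))$ is $(k-c)$-connective.
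\end{enumerate}
\end{prop}
\begin{proof}
Set $H(A):=\fib(F(A)\to F(A_\red))$.
The reduction of a bar construction is constant with value $C_\red=(C\otimes_BA)_\red$, so $H$ satisfies (iii).
It also satisfies (iv).
By Proposition \ref{nil.3}, there exists $c$ such that $H(A)$ is $(-c)$-connective whenever $\dim A\leq d$.
This proves (1).

We claim that $\cofib(F(A)\to F(A_\alpha))$ is $(k-c)$-connective for every $\alpha\colon A[k]\to A$, where for $k=0$ we require $\alpha=0$.
The case $k=0$ follows from (1).
For $k\geq 1$, condition (iii) identifies this cofiber with the realization of
\[
[j]\mapsto \cofib\big(F(A)\to F(A\otimes_\Z\Lambda_k^{\otimes j})\big).
\]
These terms are $(k-1-c)$-connective by induction on $k$, and the term for $j=0$ vanishes.
This proves the claim.
Now (2) follows from Lemma \ref{formal.4} and (iv).
\end{proof}

\section{Closed immersions}\label{closed}

Fix a geometric theory $F$.
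The goal of this section is Proposition \ref{closed.6}, which is Theorem \ref{intro.5} for a closed immersion and a principal $Z$.

\subsection{Consequences of blow-up excision}

The three lemmas here use only conditions (i) and (ii), and they give isomorphisms of pro-spectra.

\begin{lem}\label{closed.1}
If $\lvert V(g)\rvert\subset Z$, then $F(X;Z)\simeq F(\Bl_gX;Z)$.
\end{lem}
\begin{proof}
We may assume that $X$ is affine and $Z=\lvert V(x_1,\ldots,x_r)\rvert$.
Derived blow-ups commute with base change.
Applying (ii) to $X$ and to every $V(x_1^n,\ldots,x_r^n)$, we see that $F(-;Z)$ takes the blow-up square to a cartesian square.
It vanishes on the center and on the exceptional divisor, since both lie over $Z$.
\end{proof}

\begin{lem}\label{closed.2}
Let $X$ be the union of two closed subsets $Z$ and $W$.
Then we have
\[
F(X;Z)\simeq \fib\big(F(\wh{X}_W)\to F(\wh{X}_{W\cap Z})\big).
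\]
\end{lem}
\begin{proof}
For $T\to X$, let $N(T)$ be the total fiber of the square formed by $F(T)$, $F(\wh{T}_Z)$, $F(\wh{T}_W)$, and $F(\wh{T}_{W\cap Z})$.
Then $N$ is a Zariski sheaf, and $N(T)=0$ if $T$ lies over $Z$ or over $W$.
We need to show $N(X)=0$.

We may assume that $X$ is affine, $Z=\lvert V(x_1,\ldots,x_r)\rvert$, and $W=\lvert V(y_1,\ldots,y_s)\rvert$.
Every $x_iy_j$ is nilpotent.
Set $g:=(x_1,\ldots,x_r,y_1,\ldots,y_s)$.
As in Lemma \ref{closed.1}, condition (ii) gives $N(X)\simeq N(\Bl_gX)$.
On the standard chart associated with $x_i$, every $y_j$ is divisible by $x_i$.
Then $y_j^2$ is divisible by $x_iy_j$, so this chart lies over $W$.
Similarly, the chart associated with $y_j$ lies over $Z$.
Hence $N$ vanishes on all charts and on their intersections.
\end{proof}

\begin{lem}\label{closed.3}
Let $A\in \dAlg$, and let $x,a\in \pi_0A$ satisfy $x^Na=0$ with $N\geq 1$.
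Set
\[
B:=A[y]\dq (x^Ny),\quad B_m:=B\dq y^m,\quad C_m:=A\dq a^m.
\]
Then for every $j\geq 0$, we have an isomorphism of pro-spectra
\[
F(A;x)\xrightarrow{\simeq}\{F(C_m\otimes_AB_m^{\otimes_Aj};x)\}_m.
\]
\end{lem}
\begin{proof}
Set $Z:=\lvert V(x)\rvert$.
Let $\wt{X}\subset \P^j_A$ be the derived blow-up of $\Spec A$ along $(x^N,0,\ldots,0)$, with $j$ zeros.
Its first chart is the spectrum of
\[
A[y_1,\ldots,y_j]\dq (x^Ny_1,\ldots,x^Ny_j)=B^{\otimes_Aj},
\]
and the other charts lie over $Z$.
The subset $W:=\lvert V(a,y_1,\ldots,y_j)\rvert$ of the first chart is closed in $\wt{X}$, since the section $[1:0:\cdots:0]$ is closed in $\P^j_A$.
The functions $a,y_1,\ldots,y_j$ vanish where $x$ is invertible, so $\wt{X}=W\cup Z$.
The completion of $\wt{X}$ along $W$ is given by the tower
\[
B^{\otimes_Aj}\dq(a^m,y_1^m,\ldots,y_j^m)=C_m\otimes_AB_m^{\otimes_Aj}.
\]
Now combine Lemmas \ref{closed.1} and \ref{closed.2}.
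\end{proof}

\subsection{Killing torsion}

Assume from now on that $F$ is nil-bounded.

\begin{lem}\label{closed.4}
Let $A\in \dAlg$ and $x\in \pi_0A$.
Let $(A,B_m,C_m)$ be a tower of bar triples such that the tower $C_m\otimes_{B_m}A$ is constant with value $A'$.
Assume that
\[
F(A;x)\to \{F(C_m\otimes_AB_m^{\otimes_Aj};x)\}_m
\]
is a weak isomorphism for every $j\geq 0$.
Then $F(A;x)\to F(A';x)$ is a weak isomorphism.
\end{lem}
\begin{proof}
For an $A$-algebra $D$, set $F_n(D):=\fib(F(D)\to F(D\dq x^n))$, so that $F(D;x)=\{F_n(D)\}_n$.
Consider the simplicial spectra
\[
K_\bullet^{m,n}:=\cofib\big(F_n(C_m)\to F_n(C_m\otimes_AB_m^{\otimes_A\bullet})\big).
\]
For each $j$, the pro-spectrum $\{K_j^{m,n}\}_{m,n}$ is weakly zero, by the assumption for $0$ and for $j$.
The maps $C_m\to C_m\otimes_AB_m^{\otimes_Aj}$ and their base changes to $A\dq x^n$ induce isomorphisms on reductions.
All these rings have dimension $\leq \dim A$, being finite over $A$ on $\pi_0$.
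By Proposition \ref{nil.4}(1), the spectra $K_j^{m,n}$ are bounded below uniformly in $j$, $m$, and $n$.

Hence in the spectral sequence
\[
\pi_tK_j^{m,n}\Rightarrow \pi_{t+j}\lvert K_\bullet^{m,n}\rvert,
\]
each total degree involves only a finite set of $j$, and this set is independent of $m$ and $n$.
It follows that $\{\lvert K_\bullet^{m,n}\rvert\}_{m,n}$ is weakly zero.
Condition (iii), applied to the given triples and to their base changes to $A\dq x^n$, gives
\[
\lvert K_\bullet^{m,n}\rvert\simeq \cofib(F_n(C_m)\to F_n(A')).
\]
Thus $\{F(C_m;x)\}_m\to F(A';x)$ is a weak isomorphism.
Compose it with the weak isomorphism for $j=0$.
\end{proof}

\begin{lem}\label{closed.5}
Let $A\in \dAlg$, $x\in \pi_0A$, $N\geq 1$, and $k\geq 0$.
For every $A$-linear map $\alpha\colon (A\dq x^N)[k]\to A$, the map $F(A;x)\to F(A_\alpha;x)$ is a weak isomorphism.
\end{lem}
\begin{proof}
We use induction on $k$, for all $A$ at once.
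Set $B:=\Sym_A((A\dq x^N)[k])$.

Assume $k=0$.
Then $B=A[y]\dq(x^Ny)$.
The map $v\colon B\to A$ induced by $\alpha$ sends $y$ to an element $a$ with $x^Na=0$.
With the notation of Lemma \ref{closed.3}, we have $C_m=A\otimes_{v,B}B_m$, which makes $C_m$ a $B_m$-algebra.
The zero augmentation of $B$ factors through $B_1$, and hence compatibly through every $B_m$.
We obtain a tower of bar triples $(A,B_m,C_m)$ with
\[
C_m\otimes_{B_m}A\simeq A\otimes_BA=A_\alpha.
\]
Lemmas \ref{closed.3} and \ref{closed.4} finish this case.

Assume $k\geq 1$.
Then $\pi_0B=\pi_0A$, so $\alpha$ and the zero augmentation define a bar triple $(A,B,A)$ with colimit $A_\alpha$.
For every $A$-algebra $D$, the ring $D\otimes_AB$ is obtained from the zero map $(D\dq x^N)[k-1]\to D$ by Construction \ref{formal.3}.
By induction, $F(A;x)\to F(B^{\otimes_Aj};x)$ is a weak isomorphism for every $j$.
Apply Lemma \ref{closed.4} to the constant tower.
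\end{proof}

\begin{prop}\label{closed.6}
Let $Y\to X$ be a closed immersion in $\dSch/S$, let $x$ be a function on $X$, and set $Z:=\lvert V(x)\rvert$.
If $Y\to X$ is an isomorphism outside $Z$, then $F(X;Z)\to F(Y;Z)$ is a weak isomorphism.
\end{prop}
\begin{proof}
We may assume $X=\Spec A$ and $Y=\Spec A'$.
Take the factorization in the last part of Lemma \ref{formal.4}.
By Lemma \ref{closed.5}, every map $F(A;x)\to F(A^{(k)};x)$ is a weak isomorphism.
The map $A^{(k)}\to A'$ and its base changes to $A\dq x^n$ have $k$-connective fibers.
By Proposition \ref{nil.4}(2), the cofiber of $F(A^{(k)};x)\to F(A';x)$ is levelwise $(k-c-1)$-connective for $k\geq 1$, where $c$ does not depend on $k$.
Hence the homotopy pro-groups of the cofiber of $F(A;x)\to F(A';x)$ vanish in degrees $<k-c-1$ for every $k$.
\end{proof}

\section{Proof of Theorems \ref{intro.5} and \ref{intro.6}}\label{proof}

We now reduce a general proper morphism to closed immersions, and then we collect the results.

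\subsection{Reduction to closed immersions}

\begin{proof}[Proof of Theorem \ref{intro.5}]
Step 1. \emph{Making $Z$ principal.}
Working locally, we may assume that $S$ and $X$ are affine and $Z=\lvert V(x_1,\ldots,x_r)\rvert$ with $r\geq 1$.
By Lemma \ref{closed.1}, we may replace $X$ and $Y$ with their derived blow-ups along $(x_1,\ldots,x_r)$.
On the $i$th chart, the preimage of $Z$ is $\lvert V(x_i)\rvert$.
Localizing again, we may assume that $X$ is affine and $Z=\lvert V(x)\rvert$.
Set $U:=X-Z$.

Step 2. \emph{Flattening.}
For $T\to X$, let $T^\flat$ be the closed subscheme of $T^\cl$ defined by the ideal of $x$-power torsion.
The morphism $Y^\flat\to X^\flat$ is proper and is an isomorphism over $U^\cl$, which is dense in both.
By the Raynaud--Gruson theorem in the form \cite[Tag 081T]{Sta}, there is an ideal $I$ on $X^\flat$ with zero locus in $Z$ such that the classical blow-up $X'\to X^\flat$ of $I$ factors through $Y^\flat$.
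The ideal $I$ contains a power of $x$.
Choose functions $g=(g_1,\ldots,g_s)$ on $X$ that include this power and whose images generate $I$.
Set
\[
\wt{X}:=\Bl_gX,\quad \wt{Y}:=\Bl_gY=Y\times_X\wt{X}.
\]
Since $\lvert V(g)\rvert\subset Z$, Lemma \ref{closed.1} reduces the theorem to $\wt{Y}\to \wt{X}$.

The generators $g$ embed $X'$ into $\P^{s-1}_{X^\cl}$ as a closed subscheme of $\wt{X}^\cl$.
Together with $X'\to Y^\flat$, this gives a morphism $X'\to \wt{Y}^\cl$.
It is a closed immersion since $f$ is separated, and it is an isomorphism over $U$.
The function $x$ is a nonzerodivisor on $X^\flat$, and hence on $X'$.
It follows that $X'\cong \wt{Y}^\flat$.
In particular, $\wt{Y}^\flat\to \wt{X}^\cl$ is a closed immersion.

Step 3. \emph{Removing the torsion of $\wt{Y}$.}
Write $\cO:=\cO_{\wt{Y}}$, and choose $N\geq 1$ such that $x^N$ kills the $x$-power torsion of $\pi_0\cO$.
Consider
\[
\alpha\colon M:=\tau_{\geq 0}\fib(\cO\xrightarrow{x^N}\cO)\to \cO.
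\]
The homotopy sheaves of $M$ are coherent, $M$ vanishes over $U$, and the image of $\pi_0\alpha$ is the $x$-power torsion of $\pi_0\cO$.
Let $Y'\in \dSch/S$ be the relative spectrum of $\cO_\alpha$ in Construction \ref{formal.3}.
Then $Y'^\cl=\wt{Y}^\flat$, and $Y'\to \wt{Y}$ is an isomorphism over $U$.
By Step 2, both $Y'\to \wt{Y}$ and $Y'\to \wt{X}$ are closed immersions that are isomorphisms over $U$.
By Proposition \ref{closed.6}, the second map and the composite in
\[
F(\wt{X};Z)\to F(\wt{Y};Z)\to F(Y';Z)
\]
are weak isomorphisms.
Hence so is the first map.
\end{proof}

\subsection{Motivic spectra}

\begin{proof}[Proof of Theorem \ref{intro.6}]
The first claim is Proposition \ref{nil.2}.
Assume that $E$ is connective.
The small Nisnevich sites of $X$ and $X^\cl$ agree.
By Lemma \ref{log.1}, it suffices to show that $E(X_x^h)$ is $(-d)$-connective for all $X\in \dSch/S$ and $x\in X$, where $d:=\dim \cO_{X^\cl,x}$.

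Near $x$, choose a closed immersion of $X$ into an affine space over an open subscheme of $S$.
Let $S'$ be the henselization of this affine space at $x$.
Then $S'$ is an affine finite dimensional noetherian scheme, and $X_x^h\in \dSch/S'$.
By Proposition \ref{log.6}, $E(A)$ is $(-d)$-connective for every classical $A$ of finite type over $S'$ with $\dim A\leq d$.
Apply Proposition \ref{nil.3} over $S'$ with $H=E$ and $c=d$.

The estimate just proved shows that every bounded below $E$ is nil-bounded.
\end{proof}

To obtain Theorem \ref{intro.1}, apply Theorems \ref{intro.5} and \ref{intro.6} to $\bG^{\otimes q}\otimes E$ with $S=X$, and use the description of $F(\wh{X}_Z)$ for classical $X$ in Construction \ref{formal.2}.

\begin{cor}\label{proof.1}
Let $E\in \MS(S)$ be bounded below.
\begin{enumerate}
\item[\textup{(1)}] Let $U$ be a separated classical scheme of finite type over $S$.
Let $\ol{U}$ be a proper $S$-scheme containing $U$ as a dense open subscheme, with complement $Z$.
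Then the pro-groups $\pi_iE(\ol{U};Z)$ and the spectrum
\[
E_c(U):=\lim_n\fib\big(E(\ol{U})\to E(Z_n)\big)
\]
are independent of $\ol{U}$.
\item[\textup{(2)}] For every $X\in \dSch/S$, we have $E(X)\simeq \lim_kE(\tau_{\leq k}X)$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) The compactifications of $U$ form a cofiltered category, and every morphism in it is proper and is an isomorphism over $U$.
Apply Theorem \ref{intro.5}.
A weak isomorphism of towers induces an equivalence on limits by the Milnor sequence.

(2) By Zariski descent, we may assume that $S$ and $X$ are affine.
Apply Proposition \ref{nil.4}(2).
\end{proof}

\begin{rmk}\label{proof.2}
Let us explain why Theorem \ref{intro.5} fails for arbitrary motivic spectra.
Let $R:=k[x]$ with a field $k$, and set
\[
S=X:=\Spec R,\quad Y:=\Spec(R\oplus M),\quad M:=\bigoplus_{n\geq 1}(R/x^n)[n].
\]
Then $Y\to X$ is a closed immersion in $\dSch/S$ that is an isomorphism outside $Z:=\lvert V(x)\rvert$.
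Hochschild homology $\mathrm{HH}(-/R)$ is represented by a motivic spectrum, being a localizing invariant.
Its pullbacks again represent $\mathrm{HH}(-/R)$, because this functor is left Kan extended from smooth $R$-algebras.
Consider $E:=\bigoplus_{j\in \Z}\Sigma^j\mathrm{HH}(-/R)$.

A derived $R$-algebra $A$ is naturally a retract of $\mathrm{HH}(A/R)$.
Hence $\pi_0$ of the cofiber of $E(X;Z)\to E(Y;Z)$ has as a retract the tower with terms $\bigoplus_{n\geq 1}R/x^n$ and transition maps $x$.
This tower is not pro-zero.
\end{rmk}

\end{document}
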